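# Minimal flows on closed manifolds of dimension at least four

Claude

*Autonomous unpublished manuscript*

**Abstract.** G. and K. Kuperberg proved that a nonsingular flow can be modified so that all its minimal sets have codimension one. We reach codimension zero. On a closed connected manifold of dimension at least four, every nonsingular vector field is homotopic to a $C^\infty$ field whose flow is minimal and uniquely ergodic. In particular, the spheres $S^5,S^7,\dots$ carry smooth flows with every orbit dense.

## 1. Introduction

Wilson [W] showed that a nonsingular flow can be modified so that its minimal sets are tori of codimension two. Using the self-insertion of [K], G. and K. Kuperberg [KK, Theorem 1 and §4] obtained minimal sets of codimension one, and a unique such set on a closed manifold of dimension at least three. For flows on general closed manifolds, I know of no result with smaller codimension. The three-dimensional examples are studied further in [HR, I]. For foliations of codimension one in dimension at least four, Meigniez [M] made all leaves dense.

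Codimension zero means that the flow is *minimal*: every orbit is dense. Known constructions of minimal flows need special structure, such as a homogeneous space, a bundle or a torus action. Fathi and Herman [FH], following Anosov and Katok [AK], constructed minimal diffeomorphisms from locally free circle actions, and minimal flows from suitable locally free actions of the $2$-torus. Odd-dimensional spheres even carry analytic minimal diffeomorphisms [FK], but they have no locally free action of the $2$-torus. The existence of a minimal flow on $S^3$ is Gottschalk's question; see [FiH].

**Theorem.** *Let $M$ be a closed connected smooth manifold of dimension $n\ge4$. Every nowhere vanishing vector field on $M$ is homotopic, through nowhere vanishing fields, to a $C^\infty$ field whose flow is minimal and uniquely ergodic.*

**Corollary.** *For such $M$ the following are equivalent:*

1. *$\chi(M)=0$;*
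2. *$M$ has a minimal, uniquely ergodic $C^\infty$ flow;*
3. *$M$ has a minimal, uniquely ergodic $C^\infty$ diffeomorphism;*
4. *$M$ has a minimal homeomorphism.*

This is the optimal codimension for smooth oriented one-dimensional foliations of these manifolds. The theorem of [KK] also covers dimension three, open manifolds, higher-dimensional leaves, and the analytic and PL categories. I claim no improvement in those cases.

**Outline.** We build a self-inserted Wilson plug that stops every orbit near one of two solid tori, called islands. The plug is attached to a transversal $S$. Orbits can be made to drift arbitrarily slowly through the islands, so a small perturbation there can imitate a large change of holonomy along $S$. We use this to route both islands through a prescribed open set. The perturbed field is conjugate to a field of the original kind, so Baire's theorem applies.

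The mirror-symmetric plug is from [W], self-insertion is from [K], and the Baire argument follows [AK, FH]. Lemma 2 and its proof adapt the work of Berger, Gourmelon and Helfter [BGH]. The condition in Lemma 3 is analogous to the absence of sink disks in [L].

## 2. Boxes and slow holonomy

Let $\mathbb T=\mathbb R/\mathbb Z$. Let $\mathcal X$ be the space of smooth nowhere vanishing fields on $M$, with the $C^\infty$ topology. Fields $X$ and $X'$ are *equivalent*, written $X\sim X'$, if $X'=\lambda\,h_*X$ for a diffeomorphism $h$ and a smooth function $\lambda>0$.

A *box* for $X$ is an embedded $\Delta\times[0,1]$, with $\dim\Delta=n-1$, whose vertical lines are positively oriented orbit segments.

**Lemma 1.** *Suppose a region is a box for both $X$ and $X'$, the fields differ only on a compact subset of its interior, and they have the same transit map from bottom to top. Then $X\sim X'$, by an equivalence that is the identity outside the box.*

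*Proof.* Rescale $X'$ inside the box so that the transit times agree. For $p$ in the bottom, put $h(X^t p)=X'^{\,t}p$. This map is the identity near the boundary of the box. ∎

Let $\mathcal D(N)$ be the group of time-one maps of compactly supported isotopies of $N$. The support of an element will mean the support of a chosen isotopy.

Suppose $N$ is a hypersurface transverse to $X$. To *insert* $a\in\mathcal D(N)$ before or after $N$ is to add the generator of the isotopy to $X=\partial_t$ in a thin one-sided flow collar of its support. In effect, orbits then jump from $x$ to $a(x)$ on crossing $N$. By Lemma 1, the result is well defined up to equivalence, and consecutive insertions may be merged or split.

**Lemma 2.** *Let $C$ be the product of an open ball in $\mathbb R^m$, $m\ge1$, with $\mathbb T$, with coordinates $(y,\theta)$. Let $a\in\mathcal D(C)$ and let $J$ be a compact interval. For small $s>0$ there are time-dependent fields $(w^s_z)_{z\in J}$ on $C$, supported in a fixed compact set and zero for $z$ near $\partial J$, such that as $s\to0$:*

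1. *the map $a^s$ obtained by integrating $w^s_z$ over $J$ tends to $a$;*
2. *the field $\xi_s(y,\theta,z)=s\,w^s_z(y,\theta-z/s-c)$ tends to $0$ in $C^\infty$, uniformly in the constant $c$.*

Note that along orbits of $\partial_\theta+s\partial_z+\xi_s$, the point $(y,\theta-z/s-c)$, as a function of $z$, follows $w^s_z$.

*Proof.* After rescaling $y$, the ball contains the closed unit ball and $a$ is supported in $\{|y|<1\}$. Let $\mathfrak v$ be the Lie algebra of smooth fields on $C$ that vanish on $\{|y|\ge1\}$. Identify the open unit ball with $\mathbb R^m$ by
$$x=y\exp\exp\frac1{1-|y|^2}.$$
The fields $\partial_j=\partial/\partial x_j$ and $E=\sum x_j\partial_j$ are flat at $|y|=1$, so they extend by zero to elements of $\mathfrak v$.

Call a diffeomorphism *slow* if, for each small $s$, it equals a product $\exp(w_k^s)\cdots\exp(w_1^s)$ with $k$ fixed, where each $w_i^s\in\mathfrak v$ is of one of two kinds:

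- it is independent of $\theta$, and each $C^r$ norm is $O(s^{-1/2})$;
- each $C^r$ norm is $O(e^{-1/\sqrt s})$.

Slow maps form a group $\Gamma$. The lemma holds for a slow map: take $w^s_z=\sum\beta_i(z)w_i^s$, where the $\beta_i$ are bump functions of integral one with successive disjoint supports. By a diagonal argument it holds on the closure $\overline\Gamma$. It remains to show that $a\in\overline\Gamma$.

Put
$$\mathfrak g=\{w\in\mathfrak v:\exp(tw)\in\overline\Gamma\text{ for all }t\}.$$
This set is closed. It is a linear subspace by the Trotter product formula. Differentiating $\exp(tw)_*w'$ shows that it is a Lie algebra. It contains every $\theta$-independent field in $\mathfrak v$. It also contains $u(\theta)\partial_j$ for every smooth $u$, because
$$\exp(u\partial_j)=\exp(tE)\exp(e^{-t}u\partial_j)\exp(-tE),\qquad t=s^{-1/2}.$$

Let $p(x)$ and $q(x)$ have compact support. Then $[u\partial_1,p\partial_j]=u(\partial_1p)\partial_j$ lies in $\mathfrak g$, and $\partial_1p$ can be prescribed arbitrarily near $\operatorname{supp}q$. Hence $\mathfrak g$ contains
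$$u[\partial_j,x_jq\partial_j]-u[x_j\partial_j,q\partial_j]=2uq\,\partial_j .$$
Taking $p=x_1$ near $\operatorname{supp}q$, it also contains
$$[uq\partial_1,p\partial_\theta]+u'pq\,\partial_1=uq\,\partial_\theta .$$
By Fourier expansion, $\mathfrak g$ contains all fields compactly supported in $\{|y|<1\}$. The map $a$ is a limit of products of flows of such fields. ∎

## 3. The transversal

By the theorems of Whitney, Morrey and Grauert, we may assume that $M$ and the given field $Y$ are real analytic. Analyticity is used only for finiteness in Lemma 3.

### 3.1. A section with exits

A *chord* is a compact orbit segment of positive length. A *cell* is a subset of a smooth transverse hypersurface that is a combinatorial $(n-1)$-ball for some triangulation by smooth simplices.

Let $K$ be a finite disjoint union of cells. A chord is *free* if it meets $K$ exactly in its endpoints. An *exit* is a free chord that can be moved sideways so that one endpoint leaves $K$ through a smooth face of $\partial K$, while the other either stays in $\operatorname{int}K$ or leaves $K$ in the same way at the same moment.

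**Lemma 3.** *There is a finite disjoint union $K$ of cells, with a finite set of exits, such that:*

1. *every forward orbit of $Y$ meets $K$ in at least two points;*
2. *a dense set of points of $M$ lies on free chords that can be deformed, through free chords, to one of these exits.*

*Proof.* Choose a finite disjoint union $K_0$ of closed analytic transverse disks such that every sufficiently long orbit segment meets the interiors of two different disks. To obtain it, cover $M$ by flow boxes, cover their cross-sections by small disks, slide these along the flow to make them disjoint, double them, and approximate.

The first return map $R:K_0\to K_0$ is a bijection with subanalytic graph. Put
$$W^\pm=\partial K_0\cup R^{\pm1}(\partial K_0),\qquad \Omega^\pm=K_0\setminus W^\pm .$$
The sets $\Omega^\pm$ are open, and $R:\Omega^-\to\Omega^+$ is a diffeomorphism. Relatively compact subanalytic sets have finitely many components and admit finite stratifications [BM]. So $\Omega^+$ has finitely many components, and the $W^\pm$ are stratified sets of dimension $n-2$.

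In each disk $\Sigma$ choose an embedded arc that starts on $\partial\Sigma$, ends in the interior, and visits every component of $\Omega^+\cap\Sigma$. Take the arcs generic. They then meet $W^+\cup W^-$ transversally at finitely many smooth points. Since $n-1\ge3$, no chord whose interior misses $\operatorname{int}K_0$ joins two points of the arcs.

Thicken each arc to a thin closed tube with coordinates
$$(r,u,w)\in[0,1]\times\{u\in\mathbb C:|u|\le1\}\times[-1,1]^{n-4}.$$
Choose them so that $\partial\Sigma$ is $\{r=0\}$ and each of $W^\pm$ is a finite union of slices $r=\text{const}$. Thin tubes are disjoint from their images under $R$. We arrange that all this also holds for slightly larger tubes.

Let $t$ be flow time from $\Sigma$ and let $\delta>0$ be small. Replace $\Sigma$ by the closure $\Sigma'$ of the complement of its tube, together with three cells lying over the tube:
$$\begin{aligned}
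\Pi_1&=\{|u|\le\tfrac12,\ t=\delta\},\\
\Pi_2&=\{\tfrac12\le|u|\le1,\ \arg u=2\pi\kappa,\ t=(2+\kappa)\delta,\ 0\le\kappa\le1\},\\
\Pi_3&=\{|u|\le\tfrac12,\ t=4\delta\}.
\end{aligned}$$
Thus $\Sigma'$ is a slit disk and $\Pi_2$ is one turn of a helicoid. Let $K$ be the union of all these cells. The four cells project onto $\Sigma$, which gives (1).

Almost every point of $M$ lies on a free chord of one of the following types.

- *From $\Pi_1$ to $\Pi_3$.* Decrease $r$ to $0$.
- *From a slit disk to $\Pi_1$ or $\Pi_2$.* Keeping $r$ fixed, move the terminal point to $|u|=\frac12$ or to $\kappa=0$, respectively. The slice lies in $\Omega^+$, so the chord varies continuously and stays free.
- *From $\Pi_3$ or $\Pi_2$ to a slit disk.* In the same way, move the initial point to $|u|=\frac12$ or to $\kappa=1$.
- *An old chord with both endpoints outside the tubes.* Its terminal point lies in a component $O$ of $\Omega^+$. Removing the tubes and their $R$-images leaves $O$ connected. Indeed, a path in $O$ can be made to miss the arcs and their images, and can then be pushed radially out of the tubes with $r$ fixed. A tube passes through $O$, so we can move the terminal point to its side, which lies in $\partial\Sigma'$.

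In each case we reach an exit. There are finitely many components $O$ and finitely many $r$-intervals between the exceptional slices, so finitely many exits suffice. ∎

### 3.2. The box $B$ and the skeleton $L$

Choose a small ball of free chords with endpoints in $\operatorname{int}K$, away from the chosen exits. Over a solid torus in this ball choose a box $B$ disjoint from $K$.

Fix a smooth odd function $f$ with $f\ge0$ on $[-1,0]$ and $f=1$ on $[-\frac34,-\frac14]$. After rescaling $Y$ and shearing the angular coordinate, we have
$$B=\{(y,\theta,z): y\in\mathbb R^{n-2},\ |y|\le1,\ \theta\in\mathbb T,\ |z|\le1\},\qquad Y=f(z)\partial_\theta+\partial_z .$$
Let $A=\{z=-1\}$ be the bottom of $B$. The *axis* is the $y_1$-axis in $\mathbb R^{n-2}$. The *root* is the segment in $A$ where $\theta=0$, $y$ is on the axis, and $0\le y_1\le1$.

For each chosen exit and each sign $\pm$, construct a path of chords as follows, starting at that exit or a nearby one. Let $q$ be the endpoint that leaves $K$, and let $p$ be the other.

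1. Move the chord sideways until $q$ is off $K$. Then, moving sideways only slightly, slide $q$ along the flow until the chord is very short.
2. If $p$ is still in $K$, move it within $K$ to a smooth face of $\partial K$, and out. Keep the chord so short that $q$ stays off $K$.
3. Move the chord, now of small constant duration $\eta<1/100$, through $M\setminus(K\cup B)$ to the side of $B$.
4. Let its initial point enter $B$ along a curve in a hyperplane $\theta=\theta_0$. On this curve $y$ is on the axis, $y_1\le0$, and $0.3\le\pm z\le0.35$. The curve ends by running along $\{y=0\}$ to $z=\pm0.35$.

The interiors of these chords miss $K$. Their endpoints trace two arcs outside $K$, which in $B$ lie in $\theta=\theta_0$ and $\theta=\theta_0\mp\eta$. Extend both arcs along $\{y=0\}$ to $z=\pm\frac12$. We call the resulting arcs *rails* and their final points *tips*.

Choose the angular intervals of different pairs of rails to be disjoint. For generic paths the rails are smooth, embedded, pairwise disjoint, and nowhere tangent to $Y$.

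Add further disjoint arcs outside $B$, nowhere tangent to $Y$, joining boundary points of the cells and the outer end of the root in the pattern of a tree. Let $L$ be the union of $K$, the root, the rails and these arcs. It is a tree of balls and arcs, so it collapses to any initial segment of the root.

Thicken $L$ to an open embedded hypersurface $S$ transverse to $Y$. This is possible because the transverse hyperplanes containing a given tangent line of an arc form an affine space. We arrange that $S\cap B$ consists of:

- a subset of $A\cap\{|\theta|<\frac14\}$;
- one *finger* for each rail, lying in the hyperplane $\theta=\text{const}$ of that rail and in $\{\frac14<|z|<\frac34\}$.

### 3.3. Profiles

For $0<\varepsilon\le1/100$, an *$\varepsilon$-profile* is a smooth function $g(y,z)$ with values in $[0,1]$ such that:

- $g$ is even in $z$, and independent of $y$ on $\{|y|\le\varepsilon\}$;
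- $g=1$ outside $\{|y|<0.1,\ ||z|-\frac12|<0.1\}$;
- the zero set of $g$ is $\{|y|\le\varepsilon,\ ||z|-\frac12|\le\varepsilon\}$.

The two components of this zero set in $B$ are the *islands*. There are $\varepsilon$-profiles equal to $1$ outside $\{|y|<2\varepsilon,\ ||z|-\frac12|<2\varepsilon\}$: take one minus a product of bump functions.

Let $Z_g$ equal $Y$ outside $B$, and put
$$Z_g=f(z)\partial_\theta+g(y,z)\partial_z\quad\text{in }B.$$
This field is nonsingular and transverse to $S$. In $B$ it preserves $y$. If $|y|\le\varepsilon$, the orbit of $(y,\theta,-1)$ spirals onto the lower island. Otherwise it leaves $B$ at $(y,\theta,1)$, by symmetry.

We now define a parallel copy of $S$. Choose a smooth $\tau:S\to(0,2]$ that equals $2$ near $S\cap A$ and falls quickly to a very small constant, less than $\eta/4$, along the arc leaving the root. Put
$$\sigma_g(y,\theta,-1)=(y,\theta,1)\ \text{ on }S\cap A,\qquad \sigma_g(x)=Z_g^{\tau(x)}(x)\ \text{ on }S\setminus A.$$
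Let $I_g(x)$ be the $Z_g$-segment from $x$ to $\sigma_g(x)$, or the whole forward orbit of $x$ if it never reaches $\sigma_g(x)$.

After shrinking $S$, for $x\notin A$ the segment $I_g(x)$ meets $S$ only at $x$, and it meets $B$ only if $x$ is in a finger. Thus $\sigma_g$ embeds $S$ as a transversal disjoint from $S$.

Define:

- $C_\varepsilon=A\cap\{|y|<\varepsilon\}$;
- $S_\varepsilon$, the set $S$ minus the finger points with $y_1\ge\varepsilon/3$ or $|z|\ge\frac12+\varepsilon/3$;
- $S_\varepsilon^\circ=S_\varepsilon\setminus(A\cap\{y_1\le\varepsilon/3\})$.

The set $S_\varepsilon$ is an open neighbourhood of $L$ in $S$. Since $y$ is preserved in $B$, every profile $g$ satisfies
$$\text{for }x\in S^\circ_\varepsilon,\quad I_g(x)\text{ meets }S_\varepsilon\cup\sigma_g(S_\varepsilon)\text{ only in its endpoints.}\tag{$*$}$$
This property plays the role of Kuperberg's radius inequality.

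**Lemma 4.** *For each $\varepsilon$ and each open neighbourhood $U$ of $L$ in $S$, there is $\psi\in\mathcal D(U\cap S^\circ_\varepsilon)$ with $\psi(L)\subset C_\varepsilon$.*

*Proof.* Collapse $L$ to the part $L_0$ of the root where $y_1\le\varepsilon/2$. Consider an elementary collapse $L_{i+1}\searrow L_i$. Pushing the collapsing simplex in from its free face moves $L_{i+1}$ into any prescribed neighbourhood of $L_i$. This can be done by a smooth isotopy that fixes $L_i$ and is supported near that simplex. All collapsing simplices lie in $U\cap S^\circ_\varepsilon$. Since $L_0\subset C_\varepsilon$, induction on $i$ proves the lemma. ∎

### 3.4. Boxes joining an open set to the islands

**Lemma 5.** *Let $g$ be a profile, $U$ an open neighbourhood of $L$ in $S$, and $V'\subset M\setminus B$ a nonempty open set. There exist $\rho>0$, open disks $\Delta_\pm\subset U\setminus A$, nonempty open sets $\Delta^0_\pm\subset\Delta_\pm$, and an open neighbourhood $U'\subset U$ of $L$ with the following property.*

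*For every profile $\tilde g$ close to $g$ and positive on $\{|y|\ge\rho\}$, the field $Z_{\tilde g}$ has disjoint boxes $P_\pm$, with bottoms $\Delta_\pm$ and tops in $U$, such that:*

1. *$\Delta_\pm$ contains a tip $(0,\theta_\pm,\pm\frac12)$, near which the segments of $P_\pm$ run for time $\eta$ to the paired finger;*
2. *the segments starting in $\Delta^0_\pm$ meet $V'$;*
3. *$P_\pm$ meets $U'$ only in its bottom and top, and meets $\sigma_{\tilde g}(U')$ only in $\sigma_{\tilde g}(\Delta_\pm)$;*
4. *the transit maps $\Delta_-\cup\Delta_+\to U$ converge to an embedding as $\tilde g\to g$.*

*Proof.* For each sign, use Lemma 3 to choose a free chord through $V'$ and a path of free chords from it to an exit.

If the first chord meets $B$, choose it with $y$ off the axis, and begin by moving $y$ radially out of the solid torus. The rest of the path can avoid $B$, because the solid torus has connected complement in its ball.

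Continue along the path constructed in §3.2 for this exit and sign. Call step 4 of that path, together with a short preceding piece, the *final part*.

Chords with endpoints on $S$ form an $(n-1)$-manifold, locally parametrized by the initial point. Perturb the two paths in this manifold, keeping their final parts fixed. The following conditions are open and so persist: the interiors miss $K$, the endpoints lie in $U\setminus A$, the first chords meet $V'$, and all complete passages through $B$ have $y$ off the axis.

Each chord is an embedded arc, by Lemma 3(1). For a generic perturbation the paths are smooth and immersed, and two further conditions hold.

- The interiors of the chords miss the arcs of $L$. Meeting an arc is a condition of codimension $n-2\ge2$ on one parameter.
- Distinct chords are disjoint. For nearby parameters this follows from immersion. Otherwise, meeting is a condition of codimension $n-1\ge3$ on two parameters.

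Choose $\rho$ so that all complete passages through $B$ have $y$ at distance more than $2\rho$ from the axis. Replacing $Y$ by $Z_{\tilde g}$ changes neither the endpoints of these passages nor their $y$-coordinates. It does not change the final parts, where $\tilde g=1$.

Now let the initial point continue along its rail to the tip, using $Z_{\tilde g}$-chords of duration $\eta$. Their terminal points lie on the paired rail, because $y=0$ is preserved and $\tilde g(0,\pm\frac12)=0$. Their interiors lie between the two fingers and miss $S$.

We now have two disjoint embedded strips of chords whose interiors miss $L$. Take $\Delta_\pm$ to be thin disk neighbourhoods of the arcs of initial points, and then take $U'$ thin. This gives (1), (2) and the first half of (3).

These choices are uniform for $\tilde g$ near $g$. Outside $B$ nothing depends on $\tilde g$. The complete passages stay away from the axis, whereas $U'\cap B$ and the chords between paired fingers stay near it. The latter chords depend continuously on $\tilde g$, which also gives (4).

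Finally, suppose $\sigma_{\tilde g}(x)\in P_\pm$ with $x\in U'$. Then $x\notin A$, since complete passages avoid the $y$-values of $U'\cap A$. Follow the segment of $P_\pm$ backwards. Since $I_{\tilde g}(x)$ meets $S$ only at $x$, we reach $x$ within $P_\pm$. By the first half of (3), $x\in\Delta_\pm$. ∎

## 4. Standard fields

For $a,b\in\mathcal D(S)$, let $Z_g[a,b]$ be $Z_g$ with $a$ inserted before $S$ and $b$ inserted after $\sigma_g(S)$. Here $\sigma_g(S)$ is identified with $S$ by $\sigma_g$.

A field is *standard* if it has the form
$$X=Z_g[\psi,\psi^{-1}],\qquad g\text{ an }\varepsilon\text{-profile},\quad \psi\in\mathcal D(S^\circ_\varepsilon),\quad \psi(L)\subset C_\varepsilon .$$
Standard fields exist by Lemma 4. They are homotopic to $Y$ in $\mathcal X$: scale the inserted generators to zero, and then deform $g$ to $1$.

An orbit entering the first collar over $x\in\operatorname{supp}\psi$ makes a *detour*. It jumps to $\psi(x)$ and follows $I_g(\psi(x))$, without interruption by $(*)$. If this segment is finite, the orbit then jumps back to $\sigma_g(x)$. Otherwise it spirals onto the lower island. In particular, a detour that begins at a point of $K$ never ends.

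**Lemma 6.** *Let $X$ be standard. Let $D_\pm$ be cross-sections $\theta=\text{const}$ of the two islands, each midway between two paired fingers. Then every forward orbit of $X$ meets every neighbourhood of $D_-\cup D_+$.*

*Proof.* Suppose a forward orbit avoids such a neighbourhood. Then all its detours end.

Apart from detours at fingers, its motion in $B$ follows $Z_g$, with $y$ constant and $z$ nondecreasing. If that motion lasted forever, it would converge to an island and accumulate on $D_-$ or $D_+$. So the orbit leaves $B$, and every later passage from $(y,\theta,-1)$ ends at $(y,\theta,1)$.

Discard an initial piece of the orbit. Replace its detours and its passages through $B$ by the corresponding $Y$-segments. The result is a forward $Y$-orbit, which meets $K$ by Lemma 3. There the $X$-orbit begins a detour that never ends, a contradiction. ∎

## 5. The approximation step

**Proposition 7.** *Let $X=Z_g[\psi,\psi^{-1}]$ be standard, with $g$ an $\varepsilon$-profile, and let $V\subset M$ be nonempty and open. There are fields $X'$ arbitrarily close to $X$ such that:*

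1. *$X'$ is equivalent to a standard field;*
2. *every orbit of $X'$ meets $V$;*
3. *on $B\cap\{y_1>\varepsilon/3,\ |z|\le\frac12+\varepsilon/3\}$, we have $X'=Z_{\tilde g}$ for a profile $\tilde g$ that is positive there.*

*Proof.*

**Step 1: replacing $V$ by a set outside $B$.** We may replace $V$ by any nonempty open set whose closure lies in the $X$-saturation of $V$. Indeed, for fields near $X$, every orbit meeting the new set meets the old one.

Let $Q$ be the compact union of the two collars and the segments $I_g(x)$ with $x\in\operatorname{supp}\psi\setminus\operatorname{int}A$. Off $Q$ we have $X=Z_g$. A point of $Q$ leaves $Q$ by flowing forwards if it is in the second collar, and backwards otherwise. So we may assume that $\overline V$ misses $Q$, and that it either misses $B$ or lies in $\operatorname{int}B$.

Put $G=B\cap\{|y|<\varepsilon,\ |z|<\frac12+\varepsilon\}$. A point of $\operatorname{int}B\setminus\overline G$ with $y_1>\varepsilon/3$ flows without interruption to the bottom or the top of $B$. After crossing the collar there, if it meets one, it is off $Q$. It is then either outside $B$ or next to a finger, where $y_1<\varepsilon/3$. We may therefore assume one of the following:

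- (A) $\overline V\cap B=\emptyset$;
- (B) $V\subset\operatorname{int}B\setminus\overline G$, and $y_1<\varepsilon/3$ on $V$;
- (C) $V\subset G$.

In case (A) put $V'=V$, and ignore all conditions below that involve $v$ or $N$.

In the other cases pick $v\in V$ with $y(v)$ off the axis and $z(v)\ne0$. We treat $z(v)<0$. For $z(v)>0$ the argument is the same, with time reversed and the top of $B$ in place of $A$.

In case (B), let $p\in A$ be the point on the backward $Z_g$-orbit of $v$. In case (C), let $p=(y(v),\frac12,-1)$. In both cases $p\notin\operatorname{supp}\psi$. Choose a small compact neighbourhood $N$ of $p$ in $A$, disjoint from $\operatorname{supp}\psi$, on which $y$ is off the axis. Let $V'$ be a small open set just before $p$, with closure disjoint from $B\cup Q$, whose orbits enter $B$ through $N$.

In all cases fix a compact interval $J\subset(-\frac12-\varepsilon,-\frac12-\frac\varepsilon2)$ that does not contain $\pm z(v)$.

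**Step 2: a new standard field.** Choose an open neighbourhood $U$ of $L$ in $S$, with compact closure in $S_\varepsilon\cap\psi^{-1}(C_\varepsilon)$. Take it so small that the segments $I_g(x)$, $x\in\overline U$, miss $\overline{V'}$, and that no point of $\overline U\cap B$ has its $y$-coordinate in $y(N)$. This is possible because the segments over $L$ lie in $B\cup Q$, and $y$ is on the axis on $L\cap B$.

Apply Lemma 5 to $g$, $U$ and $V'$. Choose $\varepsilon'>0$ with
$$2\varepsilon'<\min\{\rho,\ \varepsilon/3,\ \min\nolimits_N|y|\}$$
and so small that
$$E_\pm=\{|y|\le\varepsilon',\ \theta=\theta_\pm,\ |z\mp\tfrac12|\le\varepsilon'\}\subset\Delta_\pm .$$
Let $g'$ be an $\varepsilon'$-profile equal to $1$ outside $\{|y|<2\varepsilon',\ ||z|-\frac12|<2\varepsilon'\}$. For small $s>0$ put
$$g_s=(1-s)g+sg',\qquad Z_s=Z_{g_s}.$$
Then $g_s$ is an $\varepsilon'$-profile and $g_s\to g$.

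By Lemma 4 choose $\psi'\in\mathcal D(U'\cap S^\circ_{\varepsilon'})$ with $\psi'(L)\subset C_{\varepsilon'}$. The field $Z_s[\psi',\psi'^{-1}]$ is standard.

**Step 3: routing its orbits through $V'$.** Let $P_\pm$ be the boxes of Lemma 5 for $g_s$, and let $H_s$ be their transit map. Choose $\varphi\in\mathcal D(\Delta_-\cup\Delta_+)$ with $\varphi(E_\pm)\subset\Delta^0_\pm$. Define elements of $\mathcal D(U)$ by
$$\omega_s^-=\psi'\circ H_s\varphi^{-1}H_s^{-1},\qquad \omega^+=\varphi\circ\psi'^{-1}.$$
By Lemma 5(4), $\omega_s^-$ converges to an element of $\mathcal D(U)$ as $s\to0$.

Shorten $P_\pm$ by removing the initial segments $I_{g_s}(x)$ and thin collars at both ends. By Lemma 5(3), the shortened boxes are boxes for $Z_s[\psi',\psi'^{-1}]$. The field $Z_s[\omega_s^-,\omega^+]$ is obtained by inserting $\varphi$ at their bottoms and $H_s\varphi^{-1}H_s^{-1}$ at their tops. The transit maps are unchanged, so Lemma 1 gives
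$$Z_s[\omega_s^-,\omega^+]\sim Z_s[\psi',\psi'^{-1}].\tag{1}$$

By Lemma 6, every orbit of the field on the right crosses one of these boxes along a segment starting in $\varphi^{-1}(\Delta^0_\pm)$. The corresponding orbit of the field on the left follows a segment starting in $\Delta^0_\pm$. Thus every orbit of $Z_s[\omega_s^-,\omega^+]$ meets $V'$.

**Step 4: realizing this field near $X$.** Form $Z_s[\psi,\psi^{-1}]$ with the same collar widths and isotopies as $X$. It tends to $X$ as $s\to0$. Put
$$a_s=\psi\,\omega_s^-\psi^{-1},\qquad b=\psi\,\omega^+\psi^{-1}.$$
These lie in $\mathcal D(\psi(U))\subset\mathcal D(C_\varepsilon)$, and $a_s$ tends to some $a\in\mathcal D(C_\varepsilon)$.

Consider the box $\{|y|<\varepsilon,\ -1\le z\le-\frac12-\frac\varepsilon2\}$ in $B$. By the definition of $S_\varepsilon$, its interior meets no collar when $s$ is small. In it $g_s$ depends only on $z$, and for $z\in J$ we have $Z_s=\partial_\theta+s\partial_z$. So for $z\in J$, the $Z_s$-orbit through $(y,\theta,z)$ entered $B$ at $(y,\theta-z/s-c_s)$, for a constant $c_s$.

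Add the field $\xi_s$ of Lemma 2 for $a$, with $c=c_s$. This precomposes the transit map of the box with $a^s$. The error $(a^s)^{-1}a_s$ tends to the identity and is supported in a fixed compact set. Insert it in the fixed layer $-0.9\le z\le-0.8$, by a perturbation tending to zero. The transit map is now precomposed with exactly $a_s$.

The reflection $z\mapsto-z$ reverses $Z_s$ in $B$. Applying the same construction to $b^{-1}$ and reflecting, we postcompose the transit map of the mirror box with $b$.

Call the resulting field $X_s$. Then $X_s\to X$, and assertion 3 of the proposition holds with $\tilde g=g_s$. By Lemma 1,
$$X_s\sim Z_s[a_s\psi,\ \psi^{-1}b]=Z_s[\psi\,\omega_s^-,\ \omega^+\psi^{-1}]\sim Z_s[\omega_s^-,\omega^+].\tag{2}$$

For the last equivalence, use the box formed by the segments $I_{g_s}(x)$, for $x$ in a neighbourhood of $\operatorname{supp}\psi$ in $S^\circ_\varepsilon$, extended across the collars of $\psi$ and $\psi^{-1}$. These segments are finite because $\varepsilon'<\varepsilon/3$. By $(*)$ the box is embedded and contains no other insertion. So $\psi$ and $\psi^{-1}$ cancel.

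Equations (1) and (2) prove assertion 1. The equivalences in (2) are supported in $B$ and near the collars and segments over $\operatorname{supp}\psi\cup\overline U$. They are therefore the identity on $V'$. Hence every orbit of $X_s$ meets $V'$, which proves assertion 2 in case (A).

**Step 5: from $V'$ to $V$.** First consider the $Z_s$-orbits starting in $N$.

In case (B) they converge, up to the level $z(v)$, to $Z_g$-orbits. If $N$ was chosen small, they cross that level in a fixed compact subset of $V$.

In case (C), the transit map from $N$ to the level $z(v)$ is the rotation by
$$\Theta(s)=\int_{-1}^{z(v)}\frac{f(z)\,dz}{(1-s)g(0,z)+s}.$$
This function is continuous and tends to infinity as $s\to0$. Restrict to a sequence $s\to0$ with $\frac12+\Theta(s)\equiv\theta(v)\pmod1$. Then the same conclusion holds. In both cases the required size of $N$ depends only on $g$, $v$ and $V$.

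Before reaching the level $z(v)$, an $X_s$-orbit from $N$ can differ from the $Z_s$-orbit in three ways.

- It may cross the correcting layer. Measured by entry points on $A$, this displacement tends to zero.
- It may cross $\{z\in J\}$. Afterwards the total displacement is $a_s$, which fixes $N$ because $N\cap\psi(U)=\emptyset$. Recall that $z(v)\notin J$.
- It may make detours at finger points $x$ with $y(x)\in y(N)$. Then $x\notin U$, so $a_s$ and $b$ fix $\psi(x)$. The detour therefore ends at $\sigma_{g_s}(x)$, on the same $Z_s$-orbit. The omitted piece lies near $Q$, so it misses $V$.

Thus, for small $s$ in our sequence, every $X_s$-orbit through $V'$ meets $V$. ∎

## 6. Proof of the theorem

Let $\mathcal F\subset\mathcal X$ be the set of fields equivalent to standard fields, and let $\mathcal A$ be its closure in $\mathcal X$. Since $\mathcal X$ is open in a Fréchet space, $\mathcal A$ is a Baire space. Each map $X\mapsto\lambda h_*X$ is a homeomorphism of $\mathcal X$ preserving $\mathcal F$.

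**Minimality is generic in $\mathcal A$.** Fix a nonempty open set $V$. By compactness of $M$, the condition that every orbit meets $V$ is open in $\mathcal X$. It is dense in $\mathcal A$: to approximate $\lambda h_*X$ with $X$ standard, apply Proposition 7 to $X$ and $h^{-1}(V)$. Letting $V$ run through a countable basis shows that the minimal fields are residual in $\mathcal A$.

**Unique ergodicity is generic in $\mathcal A$.** Let $X$ be standard, with $\varepsilon$-profile $g$. Fix $y^*$ with $y^*_1>\varepsilon/3$ and $|y^*|<\varepsilon$. The circles $O_\pm=\{y=y^*,\ z=\pm\frac12\}$ are periodic orbits of $X$. Let $\mu$ be the average of their invariant probability measures. We claim that there are $X_j\in\mathcal F$ tending to $X$ whose invariant probability measures all tend to $\mu$.

For small $r>0$ put
$$N_r^\pm=\{|y-y^*|<r,\ |z\mp\tfrac12|<r\},\qquad P=\{|y-y^*|<2r,\ |z|\le\tfrac12+\tfrac\varepsilon3\}.$$
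Take $X'$ and $\tilde g$ from Proposition 7 with $V=N_r^-$. Choose $\beta(y,z)\in[0,1]$, even in $z$, equal to $1$ on $N_r^\pm$, and compactly supported in $N_{2r}^-\cup N_{2r}^+$. For $0\le t<1$ set
$$X'_t=X'-t\beta\tilde g\,\partial_z .$$
By symmetry the transit map of $P$ is unchanged, so $X'_t\in\mathcal F$ by Lemma 1. Since $g=0$ on $N^\pm_{2r}$, for fixed $r$ we have $X'_t\to X$ as $X'\to X$, uniformly in $t$.

There is $T$ such that every $X'$-segment of duration $T$ meets $N_r^-$. An $X'_t$-orbit therefore spends time at most $T$ outside $N_{2r}^-\cup N_{2r}^+$ between successive visits to $N_r^-$. Each such visit lasts at least $2r/(1-t)$. In every passage through $P$, the orbit spends equal times in $N_{2r}^-$ and $N_{2r}^+$.

By the ergodic theorem, every invariant probability measure of $X'_t$ gives these two sets equal mass, and gives the complement of their union mass at most $T(1-t)/(2r)$. Choose $r$ small, then $X'$ close to $X$, and then $t$ close to $1$. This produces a sequence $X_j\to X$ for which any weak limit of invariant measures is $X$-invariant and gives mass $\frac12$ to each of $O_\pm$. Such a limit equals $\mu$, which proves the claim.

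The invariant probability measures of $\lambda h_*X_j$ are the normalizations of $\lambda^{-1}h_*\nu$, with $\nu$ invariant for $X_j$. So they too tend to a single measure.

For $u\in C(M)$ and $k\ge1$, consider the condition
$$\max_\nu\int u\,d\nu-\min_\nu\int u\,d\nu<\frac1k ,$$
where $\nu$ ranges over the invariant probability measures. It is open, because limits of invariant measures are invariant for the limit field. We have just shown that it is dense in $\mathcal A$. Intersecting over $k$ and a countable dense set of functions $u$ shows that the uniquely ergodic fields are residual in $\mathcal A$.

Hence minimal, uniquely ergodic fields exist arbitrarily near any standard field. Those sufficiently near it are homotopic to it in $\mathcal X$, and therefore to $Y$. ∎

**Proof of the corollary.** If $\chi(M)=0$, then $M$ has a nowhere vanishing field, so the theorem gives (1)⇒(2).

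Let $\mu$ be the invariant measure of a flow $X^t$ as in (2). For all but countably many $t>0$, the map $X^t$ is ergodic for $\mu$. If $\nu$ is invariant under such a map, then $\frac1t\int_0^tX^r_*\nu\,dr=\mu$, and extremality of $\mu$ forces $\nu=\mu$. Since $\mu$ has full support, $X^t$ is also minimal. This gives (2)⇒(3).

The implication (3)⇒(4) is trivial. Finally, (4)⇒(1) follows from Fuller's theorem [F] that a homeomorphism of a closed manifold with nonzero Euler characteristic has a periodic point. ∎
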